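\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sect}{\mathrm{sec}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\LGr}{LGr}

\begin{document}
\title{An algorithmic Lawrence--Venkatesh theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When it applies, Chabauty's method computes, to any desired precision, a finite set of $p$-adic points of a curve which contains all the rational points. We give an algorithm which does this for every curve of genus at least two over every number field. It needs no hypothesis on the Mordell--Weil rank and no conjecture. This confirms an expectation of Lawrence and Venkatesh. The algorithm does not decide which of the computed points are rational.
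\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective geometrically connected curve of genus $g>1$ over a number field $K$. By Faltings' theorem \cite{Fal} the set $X(K)$ is finite, but no algorithm is known to find it. The method of Chabauty and Coleman \cite{Cha,Col} provides a substitute. If the Mordell--Weil rank is less than $g$, and generators of a finite index subgroup are known, it produces finitely many $p$-adic points, each computable to arbitrary precision, among which all the rational points occur. The subject of this paper is whether this can be done for \emph{every} curve.

Two $p$-adic methods go beyond the rank condition. The first is the nonabelian method of Kim \cite{Kim05,Kim09}. Balakrishnan and Dogra \cite{BD} bounded the size of its depth 2 locus for curves of rank $g$ satisfying a further condition. Recently Zehavi \cite{Zeh} proved that, over $\Q$, the locus is always finite in large depth. To our knowledge, there is no algorithm which computes these loci for a general curve.

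The second is the method of Lawrence and Venkatesh \cite{LV}, which studies how a Galois representation varies in a family over $X$. They expected that it could be made to compute a finite set of $p$-adic points containing $X(K)$ \cite[\S1.5]{LV}. The problem is posed again, as a weak form of algorithmic Mordell, in \cite{BBB}. Later Alp\"oge and Lawrence \cite{AL} gave an algorithm for $X(K)$ itself, whose termination depends on the Hodge, Tate and Fontaine--Mazur conjectures. Here we solve the weaker problem unconditionally.

The statement requires three definitions. Let $v$ be a place of $K$ above $p$, and let $\cX$ be a smooth projective model of $X$ at $v$.
\begin{itemize}
\item A \emph{program for a point} $z\in X(K_v)=\cX(\cO_v)$ is one which halts on every input $n$ and returns $z \bmod p^n$.
\item Following \cite[Definition 2.7]{LV}, we call $v$ \emph{friendly} if it is unramified over $\Q$ and one of the following holds. Either $K$ has no CM subfield, or $v$ lies above a place of $K_{\mathrm{cm}}^+$ which is inert in the maximal CM subfield $K_{\mathrm{cm}}$. By Chebotarev's theorem, every number field has infinitely many friendly places.
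\item A section of $\pi_1^{\text{\'et}}(X)\to G_K$ is \emph{locally geometric} if, at each finite place $u$, it comes from a point $x_u\in X(K_u)$. We write $X(K_v)^{\sect}$ for the set of points $x_v$ which arise in this way. It contains $X(K)$.
\end{itemize}

\begin{Theorem}\label{main}
There is an algorithm with the following input:
\begin{enumerate}
\item a number field $K$ and a curve $X/K$ of genus $g>1$;
\item an odd prime $p$, unramified in $K$, such that $X$ has good reduction at all places above $p$;
\item a friendly place $v$ above $p$.
\end{enumerate}
It always terminates, and it returns an integer $N$ and programs for points $z_1,\dots,z_N\in X(K_v)$ such that
\[
X(K)\subset X(K_v)^{\sect}\subset\{z_1,\dots,z_N\}.
\]
\end{Theorem}

The finiteness of $X(K_v)^{\sect}$ at such places is due to Betts and Stix \cite{BS}. What is new is that a finite set containing it can be computed. The list may contain repetitions and points which are not rational.

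Over $\Q$ every place is friendly. Moreover, an adelic point which survives all finite \'etale descent comes from a locally geometric section \cite{HS}. Taking the product of the linear factors given by the $z_i$, we obtain a replacement, for an arbitrary curve, for the power series of Coleman's method.

\begin{Corollary}\label{overQ}
Let $X/\Q$ be a curve of genus $g>1$ with good reduction at $p\geq3$. On each residue disk one can compute, to arbitrary precision, a monic polynomial over $\Z_p$ in the local parameter which vanishes at every rational point of the disk. It also vanishes at the $p$-adic component, when this lies in the disk, of every adelic point surviving finite descent.
\end{Corollary}

Theorem \ref{main} falls short of the effective Mordell conjecture. It reduces that conjecture to deciding which of finitely many computable $v$-adic points are rational, and it says nothing about how to decide this. We also prove no bound on the running time, and the algorithm is not practical.

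On the other hand, the theorem is not a formal consequence of finiteness. Suppose that a sieve leaves at most $N$ residue classes modulo $p^n$ for every $n$. The class of a point which is not rational may be eliminated at a late stage, while another class splits in two. The lists for different $n$ then need not be the reductions of one finite list of computable points. In \S\ref{example} we show that a sieve with at most two limit points can already defeat every algorithm.

To explain the proof, we recall the argument of \cite{LV}. A rational point gives a Galois representation, and by Faltings' lemma its semisimplification belongs to a finite set. Each member of this set accounts for finitely many points, because a period map is Zariski dense. Two steps are not evidently algorithmic. One cannot tell which candidate representations exist, or which are irreducible. One also needs the filtered $\phi$-module of a representation that is known only to finite precision.

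We carry out neither step. The only filtered $\phi$-modules we compute are those of fibres of the family. From cross-ratios of the Hodge filtration and its Frobenius translates we build two power series $F$ and $H$. They have the following property on the set $Z$ of points matching a given candidate: either $H$ vanishes on $Z$, or $H$ has no zero on $Z$ and $F/H$ is constant there. The second alternative is confirmed by a finite computation whenever it holds. Until that happens, $Z$ stays close to the zeroes of $H$. This is enough to enclose $Z$ in a finite list of computable points without knowing which alternative holds.

Section \ref{sec:family} recalls what we need from \cite{LV}. Section \ref{sec:cover} proves the enclosure statement for an arbitrary pair of power series. The series are constructed in Section \ref{sec:cross}, and the sets $Z$ in Section \ref{sec:galois}. The auxiliary family and the treatment of reducible representations by Hodge weights are those of \cite{LV}. Adapting the family to a given place, and working with sections, follow \cite{BS}. The sieve on representations modulo $p^n$ is modelled on \cite{AL}.

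\section{Families of abelian varieties and their periods}\label{sec:family}

Fix $K,X,p,v$ as in Theorem \ref{main}. Let $\F_v$ be the residue field of $v$. Note that $p$ is a uniformiser of $\cO_v$. By a \emph{family} we mean a diagram
\[
\cA\longrightarrow\cX'\longrightarrow\cX
\]
over $\cO=\cO_K[1/R]$, for some integer $R$ prime to $p$. Here $\cX$ is a smooth projective model of $X$, the map $\cX'\to\cX$ is finite \'etale of degree $m\geq 1$, and $\cA$ is a projective abelian scheme over $\cX'$ of relative dimension $d\geq1$. Generic fibres are denoted by $A$ and $X'$.

A family has \emph{full monodromy} if the Zariski closure of the image of $\pi_1(X(\C),x)$, acting on $\bigoplus_{x'\mapsto x}H^1(A_{x'},\Q)$, contains the product of the symplectic groups of the summands. A closed point $y$ of $\cX'_{\F_v}$ is \emph{large} if its degree over $\F_v$ is at least $5$, and \emph{small} otherwise.

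\begin{Proposition}\label{family}
There is a family with full monodromy such that, for every $\bar x\in\cX(\F_v)$,
\begin{equation}\label{size}
\sum_{y\mapsto\bar x,\ y\text{ small}}\deg y<\frac{m}{2d}.
\end{equation}
\end{Proposition}

\begin{proof}
Let $q$ be an odd prime with $q\not\equiv0,1\bmod p$, and put $G=\F_q\rtimes\F_q^\times$. We use the Kodaira--Parshin family of \cite[\S7]{LV}. The fibre of $X'$ over $x$ classifies the connected $G$-covers of $X$ which are ramified at $x$ and nowhere else. The fibre of $A$ is isogenous to the Prym variety of the associated cover of degree $q$, so $d=(2g-1)(q-1)/2$. This family has full monodromy by \cite[Theorem 8.1]{LV}.

Choose $R$ prime to $p$ and divisible by $q(q-1)$, such that $X$ has a smooth projective model over $\cO$. The order of $G$ is invertible in $\cO$. By the specialisation theory of tame covers \cite[XIII]{SGA}, the same moduli problem is represented by a finite \'etale cover $\cX'\to\cX$. As $G$ has trivial centre, there is a universal cover, which is a smooth projective curve over $\cX'$. An idempotent of $\Z[1/|G|][G]$ cuts out $\cA$ in its Jacobian.

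It remains to prove \eqref{size}. Write $C=\cX_{\overline{\F}_v}$. A geometric point above $\bar x$ determines, compatibly with Frobenius, a surjection $\chi\colon\pi_1(C)\to\F_q^\times$. The points above a given $\chi$ correspond to the classes in $H^1(C-\bar x,\F_q(\chi))$ which do not come from $H^1(C,\F_q(\chi))$, taken up to scalars. These spaces have dimensions $2g-1$ and $2g-2$. Hence there are $q^{2g-2}$ such points, whatever $\chi$ is. The number of surjections $\chi$ is
\[
(q-1)^{2g}\prod_{\ell\mid q-1}(1-\ell^{-2g})>\tfrac12(q-1)^{2g}.
\]
Let $J_i$ be the number of points of the Jacobian of $\cX_{\F_v}$ over the extension of degree $i$. At most $J_i$ characters $\chi$ are fixed by the $i$th power of Frobenius. So the left side of \eqref{size} is at most
\[
2m(J_1+J_2+J_3+J_4)(q-1)^{-2g}.
\]
This is less than $m/2d$ once $q$ is large.
\end{proof}

We will use the following constraint on Hodge weights, which is a special case of \cite[Lemma 2.10]{LV}. It is the only place where we need $v$ to be friendly.

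\begin{Proposition}[Lawrence--Venkatesh]\label{weights}
Let $L/K$ be a finite extension, unramified above $p$. Let $W\neq0$ be a $\Q_p$-representation of $G_L$ which is unramified almost everywhere and pure of weight $1$. Suppose that at every place above $p$ it is crystalline, and that its Hodge filtration jumps only in degrees $0$ and $1$. Then
\[
\sum_{w\mid v}[L_w:K_v]\,\frac{\dim \mathrm{Fil}^1D_{\mathrm{cris}}(W|_{G_{L_w}})}{\dim W}=\frac{[L:K]}{2}.
\]
\end{Proposition}

\subsection{Local structure at $v$}\label{local}

Let $E/K_v$ be a finite unramified extension. We write $E\langle t\rangle$ for the ring of power series whose coefficients tend to zero. Such a series is \emph{computable} if we have a program which, given $n$, returns a polynomial congruent to it modulo $p^n$.

Fix a family and a point $\bar x\in\cX(\F_v)$. Choose a function $\xi$ on $\cX$, regular at $\bar x$, which reduces to a local parameter there. For $t\in\cO_v$, let $x(t)$ be the point of the residue disk $]\bar x[$ with $\xi=pt$. This identifies $]\bar x[$ with $\cO_v$.

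Let $y$ be a closed point of $\cX'_{\F_v}$ above $\bar x$, and let $E=E_y$ be the unramified extension of $K_v$ with the residue field of $y$. The point $x(t)$ lifts to a point $y(t)\in\cX'(\cO_E)$. Let $A_{y,t}/E$ be the fibre of $A$ there. Put
\[
V=V_y=H^1_{\mathrm{cris}}(\cA_y/\cO_E)[1/p],
\]
with its Frobenius $\phi$. The Hodge filtration of $A_{y,t}$ defines a $d$-dimensional subspace $\Lambda(t)\subset V$. By the crystalline comparison theorem,
\[
D_{\mathrm{cris}}\bigl(H^1_{\text{\'et}}(\overline{A}_{y,t},\Q_p)\bigr)\cong(V,\phi,\Lambda(t)).
\]

\begin{Lemma}\label{periods}
In a suitable basis of $V$, one can compute the matrix of $\phi$ to arbitrary precision. One can also find a $2d\times d$ matrix $B$ of computable series in $E\langle t\rangle$ such that the columns of $B(t)$ are a basis of $\Lambda(t)$ for every $t\in\cO_v$.
\end{Lemma}

\begin{proof}
The completed local ring of $\cX'$ at $y$ is $\cO_E[[\xi]]$. Over this ring the relative $H^1_{\mathrm{dR}}$ of $\cA$ is free. Choose a basis $e_1,\dots,e_{2d}$ whose first $d$ members span the Hodge submodule. Its value at $\xi=0$ is a basis of $V$. The identification of crystalline and de Rham cohomology is compatible with the Gauss--Manin connection $\nabla$ \cite[\S7]{BO}. Thus we may take the columns of $B$ to be
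\[
\sum_{j\geq0}\frac{(pt)^j}{j!}\,\bigl(\nabla_{\partial/\partial\xi}^{\,j}e_i\bigr)\big|_{\xi=0},\qquad 1\leq i\leq d.
\]
Since $p$ is odd, the valuation of $p^j/j!$ is at least $j/2$. So only the terms with $j<2n$ contribute modulo $p^n$.

The rest is a computation with \v Cech--de Rham cocycles for a finite affine cover $(U_i)$ of a projective scheme given by equations. The basis $e_i$ comes from coherent cohomology, and $\nabla$ is given by the formula of Katz and Oda \cite{KO}. For Frobenius, take each $U_i$ in the fibre $\xi=0$ to have \'etale coordinates, and use Hensel's lemma to lift Frobenius to a map $\phi_i$ on $U_i$ modulo $p^n$. Then $\phi$ sends a cocycle $(\omega_i,f_{ij})$ with $df_{ij}=\omega_j-\omega_i$ to
\[
\Bigl(\phi_i^*\omega_i,\ \phi_j^*f_{ij}+\int_{\phi_i}^{\phi_j}\omega_i\Bigr).
\]
The integral is defined by Taylor's formula in the coordinates. As $\phi_i\equiv\phi_j\bmod p$, it is a finite sum modulo $p^n$.
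\end{proof}

\section{Enclosing a closed set via two power series}\label{sec:cover}

This section does not involve the curve. A \emph{disk of level $n$} is a coset $a+p^n\cO_v$. Its \emph{children} are the disks of level $n+1$ inside it.

\begin{Definition}
An \emph{effectively closed set} is a subset $Z\subset\cO_v$ together with a program which lists, for each $n$, a union $U_n$ of disks of level $n$, such that $U_{n+1}\subset U_n$ and $Z=\bigcap U_n$.
\end{Definition}

By compactness, any open set containing $Z$ contains $U_n$ for all large $n$.

\begin{Definition}
A pair of computable series $F,H\in E\langle t\rangle$ is \emph{adapted} to $Z$ if $F$ and $H$ are linearly independent over $E$ and at least one of the following holds.
\begin{itemize}
\item[(A)] $H$ vanishes at every point of $Z$.
\item[(B)] $H$ vanishes at no point of $Z$, and $F/H$ is constant on $Z$.
\end{itemize}
\end{Definition}

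\begin{Proposition}\label{cover}
Given an effectively closed set $Z$ and a pair $(F,H)$ adapted to it, one can compute programs for finitely many points of $\cO_v$, among which are all the points of $Z$. The algorithm is not told which of \textup{(A)} and \textup{(B)} holds.
\end{Proposition}

We prove this after three lemmas. Multiplying by powers of $p$, we may assume that $F$ and $H$ have coefficients in $\cO_E$.

For a nonzero computable series $G$ and a disk $\Delta=a+p^n\cO_v$, let $\nu(G,\Delta)$ be the number of zeroes of $G$ in $a+p^n\cO_{\C_p}$, counted with multiplicity. By the theory of Newton polygons \cite[IV.4]{Kob}, this is the largest index at which the coefficients of $G(a+p^nt)$ attain their least valuation. Since $G\neq0$, it can be computed. The children $\Delta'$ of $\Delta$ remain disjoint over $\C_p$, so
\begin{equation}\label{subadd}
\sum_{\Delta'}\nu(G,\Delta')\leq\nu(G,\Delta).
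\end{equation}

\begin{Lemma}\label{uniform}
One can compute $M\geq1$ such that $\nu(G,\cO_v)\leq M$ for every nonzero $G$ in the $E$-span of $F$ and $H$.
\end{Lemma}

\begin{proof}
Denote coefficients by subscripts. Search for $i$ and $j$ with $\eta=F_iH_j-F_jH_i\neq0$. Choose $M\geq1$ such that all coefficients of $F$ and $H$ of index greater than $M$ are divisible by $p\eta$. Write $G=c_0F+c_1H$, scaled so that $\max(|c_0|,|c_1|)=1$. Cramer's rule gives $\max(|G_i|,|G_j|)\geq|\eta|$. On the other hand $|G_l|<|\eta|$ for $l>M$.
\end{proof}

\begin{Lemma}\label{constant}
Suppose we know an $n_0$ such that $\nu(H,\Delta)=0$ for every disk $\Delta$ of $U_{n_0}$. Then we can compute, to arbitrary precision, an element $c\in E$ such that $F-cH$ vanishes on $Z$.
\end{Lemma}

\begin{proof}
Here $H$ has no zero on $Z$, so $F/H$ is constant on $Z$. (In case (A), $Z$ is empty.) The function $|H|$ is constant on each disk of $U_{n_0}$, so we can compute $e\geq0$ with $|H|\geq|p|^e$ on $U_{n_0}$. Then $F/H$ is constant modulo $p^{n-2e}$ on each disk of level $n\geq n_0$ in $U_{n_0}$.

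For $j=0,1,2,\dots$ in turn, search for $n\geq\max(n_0,j+2e)$, larger than the previous choice, such that the values of $F/H$ on the disks of $U_n$ all agree modulo $p^j$. Such an $n$ exists by compactness. If $U_n$ is nonempty, let $c\bmod p^j$ be the common value. As the $U_n$ decrease, this is compatible with the earlier values. If $U_n$ is empty, then so is $Z$, and we take all remaining digits of $c$ to be zero.
\end{proof}

\begin{Lemma}\label{tokens}
Let $\mu$ be a computable function from disks to $\Z_{\geq0}$. Suppose that $\sum\mu(\Delta')\leq\mu(\Delta)$, the sum being over the children of $\Delta$, and that $\mu(\Delta)>0$ whenever $\Delta$ meets $Z$. Then one can compute programs for $\mu(\cO_v)$ points, among which are all the points of $Z$.
\end{Lemma}

\begin{proof}
Place $\mu(\cO_v)$ numbered markers on $\cO_v$. Suppose that each disk $\Delta$ of level $n$ carries at least $\mu(\Delta)$ markers. Move them to its children, by a fixed rule, so that each child $\Delta'$ receives at least $\mu(\Delta')$. Every marker then follows a computable nested sequence of disks, and so defines a point.

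If $z\in Z$, every disk containing $z$ carries a marker. There are finitely many markers, so one of them lies on such a disk at infinitely many levels. It defines $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
We construct $\mu$ level by level, starting with $\mu(\cO_v)=M^2$. At level $k\geq1$, search for an $n$ satisfying one of the following decidable conditions.
\begin{itemize}
\item[(a$_k$)] $U_n$ lies in the union of the disks $\Delta$ of level $k$ with $\nu(H,\Delta)>0$.
\item[(b)] $\nu(H,\Delta)=0$ for every disk $\Delta$ of $U_n$.
\end{itemize}
The search terminates. In case (A), the union in (a$_k$) is an open set containing $Z$, so (a$_k$) holds for large $n$. In case (B), the finitely many zeroes of $H$ in $\cO_{\C_p}$ lie at positive distance from the compact set $Z$, so (b) holds for large $n$.

If the search ends with (a$_k$), put $\mu(\Delta)=M\,\nu(H,\Delta)$ on the disks of level $k$, and go on to level $k+1$. By \eqref{subadd} and Lemma \ref{uniform}, the hypotheses of Lemma \ref{tokens} hold up to level $k$.

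If it ends with (b), we search no further. Let $c$ be given by Lemma \ref{constant}. Then $G=F-cH$ is a nonzero computable series vanishing on $Z$. For a disk $\Delta$ of level at least $k$, let $\Delta_0$ be the disk of level $k-1$ containing it, and put
\[
\mu(\Delta)=
\begin{cases}
\nu(G,\Delta)&\text{if }\mu(\Delta_0)>0,\\
0&\text{otherwise.}
\end{cases}
\]
If $\mu(\Delta_0)>0$, then $\mu(\Delta_0)\geq M\geq\nu(G,\Delta_0)$. Together with \eqref{subadd}, this gives the inequality required in Lemma \ref{tokens}. If $\Delta$ meets $Z$, then so does $\Delta_0$, and $G$ has a zero in $\Delta$. Hence $\mu(\Delta)>0$.

Whether or not (b) is ever found, each value of $\mu$ is computed in finite time. Lemma \ref{tokens} now gives $M^2$ points.
\end{proof}

\subsection{Example: sets with two points}\label{example}

A bound on the size of $Z$ cannot replace the adapted pair.

\begin{Lemma}
There is no algorithm which, given an effectively closed set $Z\subset\Z_p$ with at most two elements, returns programs for finitely many points containing $Z$.
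\end{Lemma}

\begin{proof}
Suppose there is one. By Kleene's recursion theorem, we may define $Z$ using the output of the algorithm on $Z$ itself. We maintain two branches of disks, which separate at some level $k$, and extend both by the digit $0$ while we wait. We wait for the list of $N$ programs, and for each program to give $k$ digits. The wait is finite: otherwise $Z$ would have two elements and the algorithm would have failed on it.

Of the two disks of level $k$, we discard one containing at least as many of the $N$ points as the other. We then split the remaining branch in two at its current level, and repeat. The number of listed points in the surviving disk is at least halved in each round. When it reaches zero we stop splitting. The resulting point of $Z$ is not on the list.
\end{proof}

\section{Power series for rational points: cross-ratios}\label{sec:cross}

We return to the setting of \S\ref{local}, and suppose that $y$ is large. Put $\Phi=\phi^{[K_v:\Q_p]}$. This bijection of $V$ is semilinear for the Frobenius $\sigma$ which generates $\Gal(E/K_v)$. For $0\leq i\leq4$ put
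\[
\Lambda_i(t)=\Phi^i\Lambda(t).
\]
Let $B_i$ be obtained by applying $\Phi^i$ to the coefficients of the columns of $B$. Since $\sigma$ fixes $t\in\cO_v$, the columns of $B_i(t)$ are a basis of $\Lambda_i(t)$. The entries of $B_i$ are computable by Lemma \ref{periods}. Put
\[
\delta=\prod_{0\leq i<j\leq4}\det(B_i\mid B_j).
\]

Where $\delta\neq0$ we have $V=\Lambda_0\oplus\Lambda_1$, and for $i=2,3,4$ the subspace $\Lambda_i$ is the graph of an isomorphism $\psi_i\colon\Lambda_0\to\Lambda_1$. The endomorphisms
\[
a=\psi_2^{-1}\psi_3,\qquad b=\psi_2^{-1}\psi_4
\]
of $\Lambda_0$ are the classical matrix cross-ratios. Let $\gamma$ be the determinant of the $d^2\times d^2$ matrix
\[
\bigl(\tr(a^ib^ja^kb^l)\bigr)_{(i,j),(k,l)},\qquad 0\leq i,j,k,l<d.
\]
As the trace form is nondegenerate, $\gamma\neq0$ exactly when the $a^ib^j$ are a basis of $\mathrm{End}(\Lambda_0)$.

By Cramer's rule, the entries of $a$ and $b$ are polynomials in $\delta^{-1}$ and the entries of the $B_i$. Choose $e$ such that $\delta^{e-1}\gamma$ and $\delta^{e}\gamma\tr(a)$ are polynomials in the entries of the $B_i$ alone. We obtain computable series
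\[
h_y=\delta^e\gamma,\qquad f_y=\delta^e\gamma\,\tr(a).
\]
Note that $h_y(t)\neq0$ if and only if the five subspaces $\Lambda_i(t)$ are pairwise transverse and $\gamma(t)\neq0$.

\begin{Lemma}\label{invariant}
Suppose that the filtered $\phi$-modules $(V,\phi,\Lambda(t))$ and $(V,\phi,\Lambda(t'))$ are isomorphic. Then $h_y(t)=0$ if and only if $h_y(t')=0$. If these values are nonzero, then $f_y/h_y$ takes the same value at $t$ and $t'$.
\end{Lemma}

\begin{proof}
An isomorphism is an $E$-linear automorphism of $V$ which commutes with $\Phi$ and carries $\Lambda(t)$ to $\Lambda(t')$. It therefore carries $\Lambda_i(t)$ to $\Lambda_i(t')$ for each $i$. So it preserves transversality, and conjugates the pair $(a,b)$ at $t$ to the pair at $t'$.
\end{proof}

The linear algebra in the next lemma is close to that of \cite[\S6]{LV}.

\begin{Lemma}\label{bad}
Let $W$ be a $\phi$-stable subspace of $V$, different from $0$ and $V$. If $\dim(W\cap\Lambda(t))\geq\frac12\dim W$, then $h_y(t)=0$.
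\end{Lemma}

\begin{proof}
We may assume that the $\Lambda_i=\Lambda_i(t)$ are pairwise transverse. Since $\Phi W=W$, the spaces $W_i=W\cap\Lambda_i$ all have the same dimension. By transversality this dimension is exactly $\frac12\dim W$, and $W=W_0\oplus W_1$.

For $i\geq2$, the space $W_i$ projects injectively, hence bijectively, to both $W_0$ and $W_1$. Thus $\psi_i(W_0)=W_1$. It follows that $a$ and $b$ preserve $W_0$, which is neither $0$ nor $\Lambda_0$. The $a^ib^j$ therefore lie in a proper subalgebra of $\mathrm{End}(\Lambda_0)$, and $\gamma(t)=0$.
\end{proof}

\begin{Lemma}\label{independent}
If the family has full monodromy, then $f_y$ and $h_y$ are linearly independent over $E$.
\end{Lemma}

\begin{proof}
The polarisation gives a symplectic form on $V$, which $\Phi$ respects up to a scalar. The $\Lambda_i(t)$ are Lagrangian for it. We first show, as in \cite[\S3]{LV}, that the formal map $t\mapsto(\Lambda_0(t),\dots,\Lambda_4(t))$ is Zariski dense in $\LGr(V)^5$.

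Embed $E$ in $\C$. As $y$ is large, the points $\sigma^iy(0)$ with $0\leq i\leq4$ are five distinct points of $X'(\C)$ above $x(0)$. The series $\sigma^i(B)$ is defined by the Gauss--Manin connection at $\sigma^iy(0)$. It therefore represents the Taylor expansion of the complex period map at that point. The series $B_i$ is obtained from it by a constant symplectic similitude. Any algebraic relation between the five formal maps holds for the complex period maps, and persists under analytic continuation. It thus holds on an orbit of the finite index subgroup of $\pi_1(X(\C),x(0))$ which fixes the fibre of $X'$. By full monodromy, this orbit is Zariski dense in the product of the five Lagrangian Grassmannians. This proves the density.

As $\LGr(V)^5$ is irreducible, it now suffices to show that, on the locus of pairwise transverse tuples, $\gamma$ is not identically zero and $\tr(a)$ is not constant. Choose dual bases of $\Lambda_0$ and $\Lambda_1$. The $\psi_i$ may then be any symmetric matrices in a dense open set. Taking $\psi_2=1$, we see that $(a,b)$ is a general pair of symmetric matrices. So $\tr(a)$ is not constant.

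Finally, let $a$ be diagonal with distinct entries, and let $b=OaO^{-1}$, where $O$ is an orthogonal matrix with no zero entry. Write $\epsilon_{ij}$ for the elementary matrices. The span of the $a^ib^j$ contains the matrices
\[
\epsilon_{ii}\cdot O\epsilon_{jj}O^{-1}=O_{ij}\,\epsilon_{ij}O^{-1},
\]
and these form a basis. Hence $\gamma$, as a polynomial in a pair of symmetric matrices, is nonzero.
\end{proof}

\section{Galois representations and the algorithm}\label{sec:galois}

In this section we fix a family which satisfies \eqref{size}, and for which $f_y$ and $h_y$ are linearly independent whenever $y$ is large. We also fix $\bar x\in\cX(\F_v)$.

We use the effective form of the Hermite--Minkowski theorem. One can list the extensions of a number field which have bounded degree and are unramified outside a given finite set: their discriminants are explicitly bounded, so they have generators of explicitly bounded height. For a finite extension $L/K$, let $\Gamma_L$ be the Galois group of its maximal extension unramified outside $pR$ and infinity. Frobenius elements are geometric.

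\begin{Lemma}[Faltings]\label{faltings}
One can compute a finite set $T_L$ of primes of $L$, not dividing $pR$, with the following property. Two continuous representations $\Gamma_L\to\GL_{2d}(\Z_p)$ whose Frobenius traces agree on $T_L$ have the same semisimplification over $\Q_p$.
\end{Lemma}

\begin{proof}
We recall the argument of \cite[Satz 5]{Fal}; see also \cite{AL}. List the quotients of $\Gamma_L$ of order at most $p^{8d^2}$. Search for primes until their Frobenius classes exhaust all conjugacy classes of these quotients, and let $T_L$ be the resulting set.

Given two representations, let $\mathcal M$ be the $\Z_p$-span of the image of $\Gamma_L$ in $M_{2d}(\Z_p)^2$. The image of $\Gamma_L$ in $(\mathcal M/p\mathcal M)^\times$ is one of the listed quotients. By Nakayama's lemma, the conjugates of the Frobenius elements at $T_L$ span $\mathcal M$. So the two traces agree on $\mathcal M$.
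\end{proof}

\subsection{Types}

A \emph{type} $\tau$ consists of the following data.
\begin{enumerate}
\item An extension $L/K$ of degree at most $m$, unramified at the primes not dividing $R$, such that
\begin{equation}\label{sizeL}
\sum_{w\mid v,\ [L_w:K_v]<5}[L_w:K_v]<\frac{[L:K]}{2d}.
\end{equation}
\item For each place $w\mid v$ of $L$, a closed point $y_w$ above $\bar x$ and a $K_v$-isomorphism $L_w\cong E_{y_w}$.
\item For each $\fq\in T_L$, an integer $a_\fq$ with $|a_\fq|\leq2d\sqrt{N\fq}$.
\end{enumerate}
There are finitely many types, and they can be listed.

For a prime $\fq$ of $L$, let $\mathcal W_\fq$ be the set of monic integer polynomials of degree $2d$ whose complex roots all have absolute value $\sqrt{N\fq}$. This is a computable finite set.

Define $Z_\tau$ to be the set of $t\in\cO_v$ for which there is a continuous representation $\rho\colon\Gamma_L\to\GL_{2d}(\Z_p)$ satisfying the following conditions.
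\begin{itemize}
\item[(R1)] For every $\fq\nmid pR$, the characteristic polynomial of Frobenius at $\fq$ lies in $\mathcal W_\fq$. For $\fq\in T_L$, the trace is $a_\fq$.
\item[(R2)] For every $w\mid v$, the restriction of $\rho$ to $G_{L_w}$ is isomorphic to $H^1_{\text{\'et}}(\overline A_{y_w,t},\Z_p)$.
\item[(R3)] For every other place $w\mid p$, the restriction of $\rho$ to $G_{L_w}$ is isomorphic to $H^1_{\text{\'et}}(\overline A_{x'},\Z_p)$ for some $x'\in X'(L_w)$.
\end{itemize}
Since $\cX'$ is proper, all these abelian varieties have good reduction. Hence $\rho$ is crystalline above $p$.

\begin{Lemma}\label{hastype}
If $x(t)\in X(K_v)^{\sect}$, then $t\in Z_\tau$ for some type $\tau$.
\end{Lemma}

\begin{proof}
Let $s$ be a locally geometric section which comes from $x(t)$ at $v$. Through $s$, the group $G_K$ acts on the geometric fibre of $X'\to X$. At each finite place $u$, this is the action on the fibre over the point $x_u$. So the action is unramified at primes not dividing $R$, and its $G_{K_v}$-orbits correspond to the closed points above $\bar x$.

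By \eqref{size}, there is a $G_K$-orbit in which the small $G_{K_v}$-orbits make up a proportion less than $1/2d$. Let $L$ be the fixed field of the stabiliser of a point of this orbit. Then \eqref{sizeL} holds, and $s|_{G_L}$ lifts to a section for $X'$. Pulling back the relative $H^1_{\text{\'et}}$ of $A\to X'$ along this lift gives a representation $\rho$ of $G_L$.

At each finite place $w$ of $L$, the lifted section comes from a point $x'\in X'(L_w)$. So $\rho|_{G_{L_w}}$ is the cohomology of $A_{x'}$. For $w\nmid pR$ it is therefore unramified, and it satisfies the Weil bounds. For $w\mid v$, the point $x'$ lies above $x(t)$, so it is $y_w(t)$ for some $y_w$ and some isomorphism $L_w\cong E_{y_w}$. This defines a type for which (R1)--(R3) hold.
\end{proof}

\begin{Lemma}\label{closed}
The set $Z_\tau$ is effectively closed, by a program which can be computed from $\tau$.
\end{Lemma}

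\begin{proof}
Define $Z_\tau(n)$ in the same way as $Z_\tau$, but with coefficients in $\Z/p^n$. Impose (R1) modulo $p^n$, and only for those $\fq$ which lie in $T_L$ or have norm at most $n$. These sets decrease with $n$.

There are finitely many homomorphisms $\Gamma_L\to\GL_{2d}(\Z/p^n)$. We can list them and test (R1) for each. Conditions (R2) and (R3) concern the fibres of the finite \'etale group scheme $A[p^n]\to X'$. By Krasner's lemma, the isomorphism class of the fibre is locally constant on $X'(L_w)$. Hence $Z_\tau(n)$ is closed.

Moreover, for a given homomorphism and a given disk $\Delta$, consider the assertion that (R2) and (R3) hold for some $t\in\Delta$. It is a first order sentence about finitely many finite extensions of $\Q_p$, with algebraic parameters. Indeed $x(t)$ and $y_w(t)$ are defined by polynomial equations and congruences. Also, an isomorphism of finite \'etale group schemes is a matrix satisfying polynomial equations. Such sentences are decidable \cite{AK,Coh}. So we can compute the union $U_n$ of the disks of level $n$ which meet $Z_\tau(n)$.

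The $U_n$ decrease. Since the $Z_\tau(n)$ are closed and decreasing, $\bigcap U_n=\bigcap Z_\tau(n)$. This intersection contains $Z_\tau$.

Conversely, let $t$ lie in every $Z_\tau(n)$. The homomorphisms which witness this form an inverse system of nonempty finite sets. Let $\rho$ be an element of its limit. It satisfies (R1), because each $\mathcal W_\fq$ is finite. Two representations over $\Z_p$ which are isomorphic modulo every $p^n$ are isomorphic, by compactness of $\GL_{2d}(\Z_p)$. This gives (R2). For (R3), the points $x'$ which work modulo $p^n$ form a decreasing sequence of nonempty closed subsets of the compact space $X'(L_w)$. Any point of their intersection will do. Hence $t\in Z_\tau$.
\end{proof}

Let $w_1,\dots,w_r$ be the places of $L$ above $v$ for which $y_w$ is large. By \eqref{sizeL}, $r\geq1$. Embed the fields $E_{y_{w_i}}$ over $K_v$ in a common unramified extension, and put
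\[
H_\tau=\prod_{i=1}^r h_{y_{w_i}},\qquad F_\tau=f_{y_{w_1}}\prod_{i=2}^r h_{y_{w_i}}.
\]

\begin{Proposition}\label{adapted}
The pair $(F_\tau,H_\tau)$ is adapted to $Z_\tau$.
\end{Proposition}

\begin{proof}
The two series are computable. They are linearly independent, because $f_y$ and $h_y$ are for every large $y$. We may assume that $Z_\tau$ is nonempty. By Lemma \ref{faltings}, all representations $\rho$ occurring in the definition of $Z_\tau$ have the same semisimplification over $\Q_p$.

Suppose first that it is irreducible. Then all the $\rho\otimes\Q_p$ are isomorphic. By (R2), for each $i$ the filtered $\phi$-module attached to $y_{w_i}$ and $t$ is independent of $t\in Z_\tau$ up to isomorphism. By Lemma \ref{invariant}, each $h_{y_{w_i}}$ vanishes either everywhere or nowhere on $Z_\tau$. If one of them vanishes everywhere, (A) holds. Otherwise $H_\tau$ has no zero on $Z_\tau$, and the same lemma shows that $F_\tau/H_\tau=f_{y_{w_1}}/h_{y_{w_1}}$ is constant there. So (B) holds.

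Suppose now that the semisimplification is reducible. Let $t\in Z_\tau$, with representation $\rho$. Then $\rho\otimes\Q_p$ has a subrepresentation $W$ of some dimension $k$ with $0<k<2d$. By (R1)--(R3), Proposition \ref{weights} applies to $W$. For $w\mid v$, the space $W_w=D_{\mathrm{cris}}(W|_{G_{L_w}})$ is a $\phi$-stable subspace of $V_{y_w}$ of dimension $k$. Its $\mathrm{Fil}^1$ is $W_w\cap\Lambda(t)$.

Assume that $\dim(W_w\cap\Lambda(t))\leq(k-1)/2$ for each of $w=w_1,\dots,w_r$. Let $\theta$ be the left side of \eqref{sizeL} divided by $[L:K]$. Proposition \ref{weights} gives
\[
\frac12\leq(1-\theta)\,\frac{k-1}{2k}+\theta,
\]
that is, $\theta\geq1/(k+1)$. Since $k+1\leq2d$, this contradicts \eqref{sizeL}. Hence $\dim(W_w\cap\Lambda(t))\geq k/2$ for some $w=w_i$. By Lemma \ref{bad}, $h_{y_{w_i}}(t)=0$. As $t\in Z_\tau$ was arbitrary, (A) holds.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

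The algorithm has two steps.

\emph{Step 1: find a family.} A family is specified by finitely many polynomials: equations for the three projective schemes, for the maps between them and for the group law, and an identification of the generic fibre of $\cX$ with $X$. Whether such data define a family can be decided by elimination theory over $\cO$. Condition \eqref{size} is a computation over a finite field. If $f_y$ and $h_y$ are linearly independent, then some $2\times2$ minor of their coefficients is nonzero, and a computation to finite precision confirms this.

Enumerate all families and run these tests in parallel. Stop when one family has been shown to satisfy \eqref{size}, and to have $f_y,h_y$ independent for every large $y$ above every $\bar x\in\cX(\F_v)$. By Proposition \ref{family} and Lemma \ref{independent}, this happens after finite time. Full monodromy is used only to prove that the search ends, and the algorithm never has to verify it.

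\emph{Step 2: treat each type.} For each $\bar x\in\cX(\F_v)$, list the types. For each type $\tau$, Lemma \ref{closed} gives a program for $Z_\tau$, and Proposition \ref{adapted} gives an adapted pair. Proposition \ref{cover} then returns programs for finitely many elements of $\cO_v$, among which are all the elements of $Z_\tau$. Compose these with the parametrisation $t\mapsto x(t)$, which is computable by Hensel's lemma.

Return all the resulting programs. There are finitely many of them, and each halts on every input. By Lemma \ref{hastype}, the points which they compute include every point of $X(K_v)^{\sect}$, and in particular every point of $X(K)$. \qed

\end{document}
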